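\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\G{{\mathcal G}}
\def\M{{\mathcal M}}
\def\Ml{{\mathcal M}_{\rm loc}}
\def\supp{{\rm supp}\,}
\def\al{\alpha}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}

\begin{document}

\title[Maximal functions associated to Cantor sets]{Estimates for maximal functions associated to Cantor sets in $\RR$ of dimension $s\le 1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal operator $\M$ defined by the dilates of a singular measure on the real line. Measures for which $\M$ is bounded on some $L^p$, $p<\infty$, were constructed by {\L}aba and Pramanik in dimensions greater than $2/3$, and by Shmerkin and Suomala in dimensions greater than $1/2$. We show that they exist in every positive dimension: given $0<s\le 1/2$ and $p>1+1/s$, we construct an Ahlfors $s$-regular measure for which $\M$ is bounded on $L^p$. The condition $p\ge 1/s$ is necessary. We also construct a measure whose support has Minkowski dimension zero and which differentiates $L^\infty$. The same construction yields a set of directions of Minkowski dimension zero along which Marstrand's projection theorem holds for every Borel set.
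\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $\mu$ be a Borel probability measure supported in the interval $[1,2]$. Its dilates give rise to the averages
$$
A_tf(y):=\int f(y-tu)\,d\mu(u),\qquad t>0,
$$
and to the maximal operator
\begin{equation}\label{defM}
\M f(y):=\sup_{t>0}|A_tf(y)|,\qquad y\in\RR.
\end{equation}
We call $\M$ bounded on $L^p$ if $\|\M f\|_p\le C\|f\|_p$ for all $f\in C_0^\infty(\RR)$. By monotone convergence and the Vitali--Carath\'eodory theorem such an estimate extends to Borel functions, and it implies that $A_tf\to f$ almost everywhere as $t\to0$, for every $f\in L^p$. The question treated here is how small the support of $\mu$ can be.

\smallskip

In higher dimensions, the model results are the spherical maximal theorem of Stein \cite{St} and the circular maximal theorem of Bourgain \cite{Bo86}. Rubio de Francia \cite{RdF} showed that $L^2$-boundedness holds for every compactly supported measure whose Fourier transform decays with an exponent greater than $1/2$. No singular measure on the line has this much decay, and there is no curvature to appeal to.

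The first singular examples on $\RR$ are due to {\L}aba and Pramanik \cite{LP}. For $2/3<s\le1$ they constructed random Cantor measures of dimension $s$ for which $\M$ is bounded on $L^p$ when $p>(2-s)/s$, and they thereby answered a question of Aversa and Preiss. Shmerkin and Suomala \cite{SS} improved these bounds and obtained Ahlfors regular examples of every dimension $s>1/2$ for which $\M$ is bounded on $L^2$. In low dimensions, {\L}aba \cite{La} used decoupling to construct Cantor measures, of dimension close to $2/q$, which satisfy an $L^q$ maximal estimate with an arbitrarily small loss of derivatives. Such an estimate gives neither $L^q$-boundedness nor differentiation. As far as we are aware, it has remained open whether $\M$ can be bounded on any $L^p$ with $p<\infty$, or whether $\mu$ can at least differentiate $L^\infty$, when the support of $\mu$ has dimension at most $1/2$.

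\medskip

Our main theorem answers this question. Recall that $\mu$ is {\it Ahlfors $s$-regular} if $\mu([u-r,u+r])\sim r^s$ for all $u\in\supp\mu$ and $0<r\le1$.

\begin{thm}\label{main}
Let $0<s\le1/2$ and $1+1/s<p<\infty$. Then there is an Ahlfors $s$-regular probability measure $\mu$ supported in $[1,2]$ whose maximal operator $\M$ is bounded on $L^p(\RR)$.
\end{thm}

The exponent is within $1$ of the best possible, as the following elementary and well-known observation shows.

\begin{prop}\label{nec}
If $\M$ is bounded on $L^p(\RR)$, $p<\infty$, then $\mu(I)\le C|I|^{1/p}$ for every interval $I$. In particular, $\dim_H(\supp\mu)\ge1/p$.
\end{prop}

Thus, for $p>3$, the infimum of the dimensions compatible with $L^p$-boundedness lies between $1/p$ and $1/(p-1)$. We do not decide what happens in the range $1/s\le p\le 1+1/s$.

For bounded functions there is no restriction on the dimension at all.

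\begin{thm}\label{zero}
There is a probability measure $\mu$ whose support $S\subset[1,2]$ has Minkowski dimension zero, such that for every $\al>0$ and every open set $E\subset\RR$
\begin{equation}\label{tauber}
|\{\M 1_E>\al\}|\le C_\al|E|.
\end{equation}
Consequently:
\begin{itemize}
\item[(a)] for every bounded Borel function $f$, $A_tf(y)\to f(y)$ for almost every $y$ as $t\to0$;
\item[(b)] if $Z\subset\RR$ is a null set, then the set of all $y$ such that $y-tS\subset Z$ for some $t>0$ is a null set.
\end{itemize}
\end{thm}

Part (b) is the analogue for $S$ of the theorem of Bourgain \cite{Bo86} and Marstrand \cite{Ma87} on unions of circles. As a by-product we obtain a result on the projections $\pi_u(y,t):=y-tu$ of the plane.

\begin{thm}\label{proj}
There is a probability measure $\nu$ on $[1,2]$, whose support has Minkowski dimension zero, with the following property. For every Borel set $E\subset\RR^2$ and $\nu$-almost every $u$ we have $\dim_H\pi_uE=\min\{1,\dim_HE\}$, and moreover $|\pi_uE|>0$ if $\dim_HE>1$.
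\end{thm}

For Lebesgue measure in place of $\nu$ this is Marstrand's theorem \cite{Ma54}. Small sets of directions which serve for a whole class of sets $E$ were studied by Fiedler and Stull \cite{FS}, who constructed them for classes of sets with additional regularity.

\medskip

Our construction has a parallel in the work of Buschenhenke, Dendrinos, Ikromov and M\"uller on hypersurfaces in $\RR^3$. Proposition 4.2 of \cite{BDIM} bounds the maximal operator over the dilates of a set in terms of the radial projection of that set alone. The extent of the set along the orbits of the dilation group costs nothing. To design our measure, we start from a Cantor measure $\nu$ and spread it along the orbit by means of a second, much thinner Cantor measure $\si$, so that
\begin{equation}\label{spread}
A_tf(y)=\int\Big(\int f(y-tvu)\,d\nu(u)\Big)\,d\si(v).
\end{equation}
Spreading cannot increase the maximal function of a non-negative $f$, and it makes the supremum in $t$ cheaper. At frequency $\la$, Sobolev embedding converts a supremum in $t$ into an $L^q$-norm at the price $\la^{1/q}$. After averaging against a measure $\si$ of dimension $\ve$, the price is only $\la^{(1-\ve)/q}$. This turns an estimate with an arbitrarily small loss, as in \cite{La}, into one with a power gain, and it already gives Theorem \ref{main} for $p>2/s$.

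To reach $p>1+1/s$, we decouple with a weight which is a negative power of an average of $|f|$. The maximal operator then reappears on the right-hand side with an exponent less than $1$, and can be absorbed.

Several ingredients are taken from earlier work. Without the weight, Proposition \ref{dec} below is in essence the decoupling inequality of {\L}aba \cite{La}. It rests on Bourgain's $\Lambda(q)$-theorem \cite{Bo89} and on a frequency localization which goes back to Pramanik and Seeger \cite{PS}. The weighted form is modelled on the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}, and the absorption argument is in the tradition of Nagel, Stein and Wainger \cite{NSW}. For curves in $\RR^n$, too, the sharp maximal theorem of Gan, Oh and Shin \cite{GOS} goes beyond what follows from sharp local smoothing \cite{GMO} and Sobolev embedding; we do not use these results.

\section{Some background on $\Lambda(q)$-sets and slowly varying weights}\label{back}

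We write $e(x):=e^{2\pi ix}$ and $\hat f(\xi):=\int f(x)e(-x\xi)\,dx$. The {\it spectrum} of $f$ is the support of $\hat f$. Constants $C_q$ depend only on $q$ and may change from line to line.

Let $q>2$. A finite set $\A\subset\ZZ$ is a {\it $\Lambda(q)$-set with constant $K$} if
$$
\Big\|\sum_{a\in\A}c_ae(at)\Big\|_{L^q([0,1])}\le K\Big(\sum_{a\in\A}|c_a|^2\Big)^{1/2}
$$
for all complex numbers $c_a$. This property passes, with the same constant, to subsets and to smaller exponents. The only deep result which we need is the following.

\begin{thm}[Bourgain \cite{Bo89}]\label{bourgain}
For every $q>2$ there is a constant $K_q$ such that, for every sufficiently large integer $N$, the set $\{1,\dots,N\}$ contains a $\Lambda(q)$-set with constant $K_q$ which has $\lceil N^{2/q}\rceil$ elements.
\end{thm}

A function $W:\RR\to(0,\infty)$ will be called a {\it $(\rho,\ka)$-weight} if
$$
W(x)\le\big(1+|x-x'|/\rho\big)^\ka\, W(x')\qquad\mbox{for all } x,x'\in\RR.
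$$
This condition is preserved when $\rho$ is decreased, and under averaging. Moreover, $W^r$ is a $(\rho,|r|\ka)$-weight for every $r\in\RR$, and the exponents $\ka$ add under multiplication. The function
$$
\chi(x):=(1+|x|)^{-2}
$$
is a $(1,2)$-weight. We fix a Schwartz function $\Phi\ge0$, $\Phi\ne0$, with spectrum in $[-1,1]$, and put $\om:=\Phi*\chi$ and $\om_\rho(x):=\rho^{-1}\om(x/\rho)$. Then $\om$ is an integrable $(1,2)$-weight, and $\om\ge\om(0)\chi$. If $0\ne f\in L^p$, then $|f|*\om_\rho$ is a $(\rho,2)$-weight with spectrum in $[-1/\rho,1/\rho]$, and $\||f|*\om_\rho\|_p\le C\|f\|_p$.

\begin{lemma}\label{bern}
Let $q>2$ and $B>0$. Let $F$ be a bounded function on $\RR$, with values in a finite-dimensional Hilbert space and with spectrum in $[-B,B]$, and let $W$ be a $(1/B,q)$-weight. Then
$$
\big(|F(t)|+B^{-1}|F'(t)|\big)^qW(t)\le C_q\int|F(t')|^qW(t')\,B\chi(B(t-t'))\,dt'.
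$$
\end{lemma}

\begin{proof}
Let $\psi$ be a Schwartz function with $\hat\psi=1$ on $[-2,2]$. Then $F(t)=\int F(t')B\psi(B(t-t'))\,dt'$, and $B^{-1}F'(t)$ is given by the same formula with $\psi'$ in place of $\psi$. Apply H\"older's inequality and use $W(t)\le(1+B|t-t'|)^qW(t')$.
\end{proof}

\begin{lemma}\label{sq}
For $q>2$ there is a constant $c_q$ with the following property. Let $\A$ be a $\Lambda(q)$-set with constant $K$. For $a\in\A$, let $F_a$ be a bounded function with spectrum in $[a,a+2]$, and let $W$ be a $(1,q)$-weight. Then
$$
\int\Big|\sum_{a\in\A}F_a\Big|^qW\le c_qK^q\int\Big(\sum_{a\in\A}|F_a|^2\Big)^{q/2}W.
$$
\end{lemma}

\begin{proof}
Put $H_a(t):=e(-at)F_a(t)$. The $\ell^2(\A)$-valued function $H=(H_a)_a$ has spectrum in $[-2,2]$. For $k\in\ZZ$ and $t\in[k,k+1]$,
$$
\sum_aF_a(t)=\sum_aH_a(k)e(at)+\int_k^t\sum_aH_a'(t')e(at)\,dt'.
$$
By Minkowski's inequality and the $\Lambda(q)$-property, the norm of this function in $L^q([k,k+1])$ is at most $K\big(|H(k)|+\sup_{[k,k+1]}|H'|\big)$. On $[k,k+1]$ the weight $W$ varies at most by the factor $2^q$. Lemma \ref{bern} with $B=2$ therefore gives
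$$
\int_k^{k+1}\Big|\sum_aF_a\Big|^qW\le C_qK^q\int|H(t')|^qW(t')\chi(k-t')\,dt'.
$$
It remains to sum over $k$.
\end{proof}

Finally, let $z\ge0$ and $g>0$ be random variables. Writing $z^2=(z^2g^{2/q-1})\,g^{1-2/q}$ and applying H\"older's inequality, we find that
\begin{equation}\label{holder}
(\EE z)^q\le(\EE z^2)^{q/2}\le(\EE g)^{q/2-1}\,\EE\big(z^qg^{1-q/2}\big).
\end{equation}

\section{Multiplicative Cantor measures, and proof of Proposition \ref{nec}}\label{cantor}

All our measures will be of the following form. Let $8\le L_1\le L_2\le\dots$ be real numbers, and put
$$
\de_0:=1,\qquad\de_j:=(L_1\cdots L_j)^{-1}.
$$
For $j\ge1$, let $\A_j$ and $\B_j$ be non-empty sets of integers in $[0,L_j/8]$, with $n_j$ and $m_j$ elements, respectively. Choose digits $a_j\in\A_j$ and $b_j\in\B_j$ independently and uniformly at random, and put
$$
X:=\sum_{j\ge1}a_j\de_j,\qquad Y:=\sum_{j\ge1}b_j\de_j.
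$$
We denote by $\nu$, $\si$ and $\mu$ the laws of $e^X$, $e^Y$ and $e^{X+Y}$. Then \eqref{spread} holds. Since
\begin{equation}\label{tail}
0\le\sum_{i>j}a_i\de_i\le\frac18\sum_{i\ge j}\de_i\le\frac{\de_j}7,
\end{equation}
and likewise for the digits $b_i$, all three measures are supported in $[1,e^{2/7}]\subset[1,2]$.

By \eqref{tail}, the $m_1\cdots m_J$ possible sums $\sum_{j\le J}b_j\de_j$ are $\frac67\de_J$-separated, and $Y$ exceeds such a sum by at most $\de_J/7$. The logarithm is $1$-Lipschitz on $[1,2]$, and so
\begin{equation}\label{frost}
\si(I)\le\frac2{m_1\cdots m_J}\qquad\mbox{for every interval $I$ with }|I|\le\de_J.
\end{equation}

Let $q>2$. An index $j$ will be called {\it $q$-admissible} if $\de_{j-1}L_j\le1$ and if $\A_j$ is a $\Lambda(q)$-set with a specified constant $K$. To such an index we attach the number
\begin{equation}\label{gamma}
\ga_j:=c_qK^qn_j^{-q/2},
\end{equation}
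where $c_q$ is the constant from Lemma \ref{sq}.

\begin{proof}[Proof of Proposition \ref{nec}]
Here $\mu$ is arbitrary. Let $u_0\in[1,2]$ and $r>0$, and choose $f\in C_0^\infty$ with $1_{[-2r,2r]}\le f\le1_{[-3r,3r]}$. If $y\in[u_0,2u_0]$ and $t=y/u_0$, then $|y-tu|\le2r$ whenever $|u-u_0|\le r$. Hence $\M f\ge\mu([u_0-r,u_0+r])$ on an interval of length at least $1$, while $\|f\|_p^p\le6r$. The bound on the dimension follows from the mass distribution principle.
\end{proof}

\section{Auxiliary estimates for the frequency-localized operators}\label{aux}

Throughout this section we fix $q>2$ and measures $\nu,\si,\mu$ as in Section \ref{cantor}. In the first two subsections we also fix $J\ge0$, a set $\G\subset\{1,\dots,J\}$ of $q$-admissible indices, and a number $\la\ge1/\de_J$. We put
$$
L:=L_{J+1},\qquad D:=\prod_{j\in\G}\ga_j,
$$
and we let $\Xi$ be one of the two intervals $\pm[\la,\la+\la/L]$.

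\subsection{A weighted decoupling estimate}

\begin{prop}\label{dec}
Let $f_u(x)$ be a bounded Borel function of $(u,x)$ such that each $f_u$ has spectrum in $\Xi$, and let $w$ be an $(L/\la,2)$-weight. Put
$$
F(y,t):=\int f_u(y-tu)\,d\nu(u),\qquad G(y,t):=\int w(y-tu)\,d\nu(u).
$$
Then
$$
\iint|F|^qG^{1-q/2}\chi(t)\,dy\,dt\le2D\iint|f_u(x)|^qw(x)^{1-q/2}\,dx\,d\nu(u).
$$
\end{prop}

\begin{proof}
After complex conjugation we may assume that $\Xi\subset(0,\infty)$. For a word $I=(a_1,\dots,a_j)$, let $\nu_I$ be the law of $e^X$ conditioned on these first $j$ digits, and define $F_I$ and $G_I$ with $\nu_I$ in place of $\nu$. Put
$$
E_I:=\iint|F_I|^qG_I^{1-q/2}\chi(t)\,dy\,dt,
$$
and let $E_j$ be the mean of $E_I$ over all words of length $j$. We have to estimate $E_0$.

If $I$ has length $j-1$, then $F_I$ and $G_I$ are the means of $F_{Ia}$ and $G_{Ia}$ over $a\in\A_j$. So \eqref{holder} shows that $E_{j-1}\le E_j$ for every $j$. Applying \eqref{holder} to the measures $\nu_I$, and using $\int\chi=2$, we also get
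$$
E_J\le2\iint|f_u(x)|^qw(x)^{1-q/2}\,dx\,d\nu(u).
$$
It therefore suffices to prove that
\begin{equation}\label{step}
E_{j-1}\le\ga_jE_j\qquad\mbox{for } j\in\G.
\end{equation}

Fix $j\in\G$ and a word $I=(a_1,\dots,a_{j-1})$, and put $u_I:=\exp(\sum_{i<j}a_i\de_i)$. Let $a\in\A_j$ and $u\in\supp\nu_{Ia}$. By \eqref{tail} we have $u=u_Ie^z$, where
$$
0\le z-a\de_j\le\de_j/7,\qquad 0\le z\le\de_{j-1}/7.
$$
Admissibility gives $\de_{j-1}^2\le\de_j$, so that $0\le e^z-1-z\le z^2\le\de_j/49$. Hence
\begin{equation}\label{theta}
\theta(u):=\frac{u-u_I}{u_I\de_j}\in[a,a+1],\qquad\mbox{and in particular}\quad\theta(u)\le\frac L4.
\end{equation}
Put $h:=1/(\la u_I\de_j)$, and note that $h\le1$. We introduce new coordinates $(y_0,\tau)$ by
$$
y=y_0-u_Ih\tau,\qquad t=-h\tau.
$$
This linear change of variables has constant Jacobian, and
$$
y-tu=y_0+\theta(u)\tau/\la.
$$

Now fix $y_0$, and regard all functions as functions of $\tau$. The spectrum of $f_u(y_0+\theta(u)\tau/\la)$ is contained in $\theta(u)\cdot[1,1+1/L]$. By \eqref{theta}, $F_{Ia}$ thus has spectrum in $[a,a+2]$. Again by \eqref{theta}, $w(y_0+\theta(u)\tau/\la)$ is a $(1,2)$-weight for every $u\in\supp\nu_I$, and hence so is $G_I$. Since $h\le1$, it follows that
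$$
W:=G_I^{1-q/2}\,\chi(-h\tau)
$$
is a $(1,q)$-weight. Lemma \ref{sq}, followed by \eqref{holder}, yields
\begin{align*}
\int|F_I|^qW\,d\tau&\le\ga_j\int\Big(\frac1{n_j}\sum_{a}|F_{Ia}|^2\Big)^{q/2}W\,d\tau\\
&\le\frac{\ga_j}{n_j}\sum_a\int|F_{Ia}|^qG_{Ia}^{1-q/2}\chi(-h\tau)\,d\tau.
\end{align*}
Integrating in $y_0$ and averaging over $I$, we obtain \eqref{step}.
\end{proof}

\subsection{The gain from spreading along the dilation orbit}

\begin{prop}\label{gain}
Let $f$ be a bounded function with spectrum in $\Xi$, and let $w$ be an $(L/\la,2)$-weight. Then there is a measurable function $H\ge0$ such that
\begin{equation}\label{point}
|A_tf(y)|^q\le H(y)\,\big(A_tw(y)\big)^{q/2-1}\qquad\mbox{for } y\in\RR,\ 1\le t\le2,
\end{equation}
and
\begin{equation}\label{intH}
\int H\le C_q\,\frac{\la D}{m_1\cdots m_J}\int|f|^qw^{1-q/2}.
\end{equation}
\end{prop}

\begin{proof}
Define $F$ and $G$ as in Proposition \ref{dec}, with $f_u=f$, and put $U:=|F|^qG^{1-q/2}$. By \eqref{spread}, $A_tf(y)$ and $A_tw(y)$ are the $\si$-averages in $v$ of $F(y,tv)$ and $G(y,tv)$. So \eqref{holder} gives
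$$
|A_tf(y)|^q\le\big(A_tw(y)\big)^{q/2-1}\int U(y,tv)\,d\si(v).
$$
Let $B:=4\la$. For fixed $y$, the function $F(y,\cdot)$ has spectrum in $[-B,B]$, and $G(y,\cdot)^{1-q/2}\chi$ is a $(1/B,q)$-weight. Since $\chi\ge1/25$ on $[0,4]$, Lemma \ref{bern} shows that, for $t,v\in[1,2]$,
$$
U(y,tv)\le C_q\int U(y,t')\chi(t')\,B\chi(B(tv-t'))\,dt'.
$$
Decompose the range of $v$ into intervals of length $1/\la\le\de_J$. Then \eqref{frost} implies that
$$
\int B\chi(B(tv-t'))\,d\si(v)\le\frac{C\la}{m_1\cdots m_J},
$$
uniformly in $t\in[1,2]$ and $t'\in\RR$. Hence \eqref{point} holds with
$$
H(y):=\frac{C_q\la}{m_1\cdots m_J}\int U(y,t')\chi(t')\,dt',
$$
and \eqref{intH} follows from Proposition \ref{dec}.
\end{proof}

\subsection{Dyadic frequency decomposition}\label{dyadic}

Choose smooth, real, even functions $\beta_0$ and $\beta$, supported in $\{|\xi|\le2\}$ and $\{1/2\le|\xi|\le2\}$, such that $\beta_0(\xi)+\sum_{l\ge1}\beta(2^{-l}\xi)=1$. Let $P_0,P_1,\dots$ be the corresponding Fourier multiplier operators, and put
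$$
\Ml f:=\sup_{1\le t\le2}|A_tf|.
$$
For $l\ge1$, let $J=J(l)$ be the largest index with $2^{l-1}\de_J\ge1$. Given a set $\G\subset\{1,\dots,J\}$ of $q$-admissible indices, we put $L:=L_{J+1}$ and
\begin{equation}\label{Gamma}
\Ga_l:=\frac{1}{\de_{J+1}\,m_1\cdots m_J}\prod_{j\in\G}\ga_j
=L\prod_{j\le J}\frac{L_j}{m_j}\prod_{j\in\G}\ga_j.
\end{equation}

Let $\eta:=2^{l-2}/L$. By means of a smooth partition of unity at scale $\eta$, we split $P_l$ into at most $CL$ multiplier operators $Q$, each of whose multipliers is supported in an interval of length at most $2\eta$. This interval is contained in some
$$
\Xi=\pm[\la,\la+\la/L],\qquad\mbox{with}\quad\frac1{\de_J}\le2^{l-1}\le\la\le2^{l+1}\le\frac4{\de_{J+1}}.
$$
The kernel of $Q$ is bounded by $C\eta\chi(\eta x)$. Consequently
\begin{equation}\label{dom}
|Qf|\le Cw_l,\qquad\mbox{where}\quad w_l:=|f|*\om_{1/\eta}.
\end{equation}
If $f\ne0$, then $w_l$ is an $(L/\la,2)$-weight, because $1/\eta\ge L/\la$. Its spectrum lies in $[-2^{l-5},2^{l-5}]$.

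\begin{cor}\label{piece}
Let $l\ge1$ and $p:=q/2+1$. Then
\begin{align}
\|\Ml P_lf\|_q&\le C_qL\,\Ga_l^{1/q}\,\|f\|_q,\label{Lq}\\
\|\Ml P_lf\|_p&\le C_qL\,\Ga_l^{1/q}\,\|f\|_p^{p/q}\,\|\Ml w_l\|_p^{1-p/q}.\label{Lp}
\end{align}
\end{cor}

\begin{proof}
It suffices to prove these estimates, without the factor $L$, for each $Qf$. Proposition \ref{gain} with $w\equiv1$ gives \eqref{Lq}. With $w=w_l$, the same proposition and \eqref{dom} give
$$
\Ml Qf\le H^{1/q}(\Ml w_l)^{1/2-1/q},\qquad\int H\le C_q\Ga_l\int w_l^{p}\le C_q\Ga_l\|f\|_p^p.
$$
Since $1/2-1/q=1-p/q$ and $\frac1q+\frac1p\big(1-\frac pq\big)=\frac1p$, H\"older's inequality yields \eqref{Lp}.
\end{proof}

The passage from $\Ml$ to $\M$ is standard. For $k\in\ZZ$, let $P_{l,k}$ be the operator whose multiplier is that of $P_l$, evaluated at $2^k\xi$, and put
$$
\M^lf:=\sup_{k\in\ZZ}\ \sup_{2^k\le t\le2^{k+1}}|A_tP_{l,k}f|.
$$
Then $\M f\le\sum_{l\ge0}\M^lf$ for $f\in C_0^\infty$. For $2^k\le t\le 2^{k+1}$, the kernel of $A_tP_{l,k}$ is bounded by $C_l2^{-k}\chi(2^{-k}x)$. Thus each $\M^l$ is dominated by a multiple of the Hardy--Littlewood maximal operator. Moreover, for $l\ge1$ and $2\le r<\infty$,
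\begin{equation}\label{global}
\|\M^l\|_{r\to r}\le C\,\|\Ml P_l\|_{r\to r},
\end{equation}
with an absolute constant $C$. Indeed, let $\Delta_i$ be a smooth dyadic frequency cut-off whose multiplier equals $1$ for $2^{i-1}\le|\xi|\le2^{i+1}$. Then $P_{l,k}=P_{l,k}\Delta_{l-k}$, and scaling gives
$$
\|\M^lf\|_r^r\le\|\Ml P_l\|_{r\to r}^r\sum_{i\in\ZZ}\|\Delta_if\|_r^r.
$$
Finally, $(\sum_i\|\Delta_if\|_r^r)^{1/r}\le C\|f\|_r$, by interpolation between $r=2$ and $r=\infty$.

\section{Estimation of the maximal operator $\M$ when the digit sets do not depend on the scale}\label{selfsim}

In this section we prove Theorem \ref{main}. Given $s$ and $p$, put $q:=2p-2$. Then $p=q/2+1$ and $2/q<s\le1/2$.

\subsection{The choice of the measure}

Let $N$ be a large integer. By Theorem \ref{bourgain}, we may choose a $\Lambda(q)$-set $\A\subset\{1,\dots,N\}$ with constant $K_q$ which has $n:=\lceil N^{2/q}\rceil$ elements. Put
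$$
m:=\big\lceil(8N)^s/n\big\rceil,\qquad L:=(nm)^{1/s}.
$$
Then $8N\le L\le C_sN$, and $m\to\infty$ as $N\to\infty$. Since $s+2/q<1$, we also have $mn^2\le N$ for large $N$. We can therefore select, one after the other, $m$ elements of $\{1,\dots,N\}$ such that no difference of two of them belongs to $\A-\A$; each selected element excludes at most $n^2$ candidates. Let $\B$ be the set of these elements. Then the $nm$ sums $a+b$, with $a\in\A$ and $b\in\B$, are distinct.

We take $L_j:=L$, $\A_j:=\A$ and $\B_j:=\B$ for every $j$. The digits $a_j+b_j$ of $X+Y$ are uniformly distributed on a set of $nm=L^s$ integers. By \eqref{tail}, prescribing the first $j$ of them confines $X+Y$ to an interval of length $\frac27L^{-j}$. These intervals are $\frac57L^{-j}$-separated, and each of them has probability $L^{-js}$. So the law of $X+Y$ is Ahlfors $s$-regular, and hence so is its image $\mu$ under the exponential map.

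Every index $j\ge2$ is $q$-admissible, with $\ga_j=\ga:=c_qK_q^qn^{-q/2}\le c_qK_q^q/N$. We now fix $N$ so large that, in addition,
$$
\frac{L\ga}m\le\frac{C_sc_qK_q^q}m\le\frac12.
$$
From here on, constants may depend on $s$, $p$ and $N$. With $\G=\{2,\dots,J(l)\}$, formula \eqref{Gamma} gives $\Ga_l\le C2^{-J(l)}$. Since $J(l)+1>(l-1)/\log_2L$, we deduce from \eqref{Lp} that, for some $c>0$,
\begin{equation}\label{boot}
\|\Ml P_lf\|_p\le C2^{-cl}\,\|f\|_p^{p/q}\,\|\Ml w_l\|_p^{1-p/q},\qquad l\ge1.
\end{equation}

\subsection{The absorption argument}

For $k\ge1$, let $R_k$ be the smallest constant such that $\|\Ml f\|_p\le R_k\|f\|_p$ for all $f\in L^p$ with spectrum in $[-2^k,2^k]$. Such a function is reproduced by convolution with a Schwartz function, so that $\Ml f\le C_k|f|*\om$. Thus $R_k<\infty$.

For such an $f$ we have $f=\sum_{l=0}^{k+1}P_lf$, and $\Ml P_0f\le C|f|*\om$. For $1\le l\le k+1$, the spectrum of $w_l$ also lies in $[-2^k,2^k]$. Hence $\|\Ml w_l\|_p\le CR_k\|f\|_p$. Summing \eqref{boot} over $l$, we find that
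$$
R_k\le C+CR_k^{1-p/q},
$$
where $C$ does not depend on $k$. Since $0<1-p/q<1$ and $R_k$ is finite, it follows that $\sup_kR_k<\infty$.

Now let $f\in L^p$ be arbitrary. Every $w_l$ has compact spectrum, so $\|\Ml w_l\|_p\le C\|f\|_p$, and \eqref{boot} becomes
$$
\|\Ml P_lf\|_p\le C2^{-cl}\|f\|_p.
$$
By \eqref{global}, the norms $\|\M^l\|_{p\to p}$ are summable. This proves Theorem \ref{main}. \qed

\section{Estimation of the maximal operator $\M$ when the support has dimension zero}\label{dimzero}

We turn to Theorem \ref{zero}. Here the exponent $q$ will tend to infinity with the frequency, and only \eqref{Lq} is needed.

\subsection{The choice of the measure}

We divide the indices into consecutive {\it stages} $j_{i-1}<j\le j_i$, $i=4,5,\dots$, where $j_3:=0$. In stage $i$ we take
$$
L_j:=8N_i,\qquad n_j=m_j:=\lceil N_i^{2/i}\rceil,\qquad\B_j:=\{1,\dots,m_j\},
$$
and we let $\A_j\subset\{1,\dots,N_i\}$ be a $\Lambda(i)$-set with constant $K_i$ and with $n_j$ elements. Then $\A_j$ is also a $\Lambda(i-1)$-set with this constant. For either of the exponents $q=i-1$ and $q=i$, the number \eqref{gamma} satisfies
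$$
\frac{L_j\ga_j}{m_j}\le8c_qK_i^qN_i^{1-(q+2)/i}\le8c_qK_i^qN_i^{-1/i}.
$$
We first fix the whole sequence $N_4<N_5<\dots$, growing so fast that
\begin{equation}\label{half}
\frac{L_j\ga_j}{m_j}\le\frac12\qquad\mbox{for $j$ in stage $i$ and } q\in\{i-1,i\}.
\end{equation}
The numbers $j_4<j_5<\dots$ will be chosen inductively. Our first requirement is that
\begin{equation}\label{adm}
\de_{j_{i-1}}\le\frac1{8N_i}\qquad\mbox{for } i\ge5.
\end{equation}
It ensures that every index in stage $i\ge5$ is both $i$-admissible and $(i-1)$-admissible.

For $i\ge6$, let $T_i$ be the set of all $l$ such that $J=J(l)$ belongs to stage $i$. For $l\in T_i$ we use the exponent $q:=i-1$ and the set $\G:=\{j_{i-2}+1,\dots,J\}$, which lies in stages $i-1$ and $i$. By \eqref{Gamma} and \eqref{half},
$$
\Ga_l\le8N_{i+1}\,\de_{j_{i-2}}^{-1}\,2^{j_{i-2}-J}.
$$
By \eqref{Lq} and \eqref{global}, with a fixed constant $C_q\ge1$,
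\begin{equation}\label{epsl}
\|\M^l\|_{q\to q}\le\ve_l:=C_qL_{J+1}\Ga_l^{1/q}.
\end{equation}
At most $1+\log_2(8N_{i+1})$ values of $l$ give rise to the same $J$. Summing over $J>j_{i-1}$, we obtain
$$
\sum_{l\in T_i}\ve_l\le B_i\,2^{-j_{i-1}/(i-1)},
$$
where $B_i$ depends only on $i$, on the sequence $N_4,N_5,\dots$, and on $j_4,\dots,j_{i-2}$. We can therefore choose $j_{i-1}$ so large that, besides \eqref{adm},
\begin{equation}\label{small}
\sum_{l\in T_i}\ve_l\le4^{-i}\qquad\mbox{for } i\ge6.
\end{equation}
This completes the construction.

Observe that $\log(n_jm_j)/\log L_j\to0$ as $j\to\infty$. Moreover, \eqref{adm} gives $\de_{J+1}\ge\de_J^2$ for $J\ge j_4$. Hence
\begin{equation}\label{count}
\prod_{j\le J+1}n_jm_j=\de_J^{-o(1)}\qquad\mbox{as } J\to\infty.
\end{equation}
By \eqref{tail}, the supports of $\mu$ and $\nu$ can be covered by this many intervals of length $\de_{J+1}$. Applying this for $\de_{J+1}<r\le\de_J$, we see that they are covered by $r^{-o(1)}$ intervals of length $r$. Both supports thus have Minkowski dimension zero.

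\subsection{Proof of Theorem \ref{zero}}

Let $E$ be an open set of finite measure, and let $f\in C_0^\infty$ satisfy $0\le f\le1_E$. Only finitely many $l$ belong to none of the sets $T_i$. Their total contribution is dominated by a multiple of the Hardy--Littlewood maximal function of $f$, and so it exceeds $\al/2$ only on a set of measure at most $C|E|/\al$. For $i\ge6$, \eqref{epsl}, \eqref{small} and Chebyshev's inequality in $L^{i-1}$ give
$$
\Big|\Big\{\sum_{l\in T_i}\M^lf>2^{-i}\al\Big\}\Big|\le\big(2^{-i}/\al\big)^{i-1}|E|.
$$
The right-hand side is summable in $i$ for every $\al>0$, and $\sum_{i\ge6}2^{-i}<1/2$. Hence $|\{\M f>\al\}|\le C_\al|E|$. Letting $f$ increase to $1_E$, we obtain \eqref{tauber}.

To prove (a), let $f$ be a Borel function with $|f|\le1$, and let $\ve>0$. By Lusin's theorem there are a continuous function $g$ with $|g|\le1$ and an open set $E$ with $|E|<\ve$ such that $f=g$ outside $E$. For $y\notin E$,
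$$
\limsup_{t\to0}|A_tf(y)-f(y)|\le2\M1_E(y).
$$
The set where the left-hand side exceeds $2\al$ therefore has outer measure at most $(1+C_\al)\ve$. Since $\ve$ and $\al$ are arbitrary, (a) follows.

To prove (b), cover $Z$ by an open set $E$ of arbitrarily small measure. If $y-tS\subset Z$, then $\M1_E(y)=1$, and it remains to apply \eqref{tauber} with $\al=1/2$. \qed

\section{Projections along a set of directions of dimension zero}\label{projections}

We finally prove Theorem \ref{proj}, for the measure $\nu$ constructed in Section \ref{dimzero}. We use Frostman's lemma, the energy criterion and the product inequality for Hausdorff dimension; see \cite[Chapter 8]{Mat}.

\medskip
\noindent{\bf Case 1: $\dim_HE>1$.} After a dilation, $E$ carries a compactly supported probability measure $\vartheta$, supported in the unit disc, such that $\vartheta(B(z,r))\le Cr^a$ for all discs and some $a\in(1,2)$. Its projections $\vartheta_u:=(\pi_u)_*\vartheta$ are supported in $(-3,3)$. We claim that
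\begin{equation}\label{ac}
\sum_{l\ge0}\int\|P_l\vartheta_u\|_{L^1([-3,3])}\,d\nu(u)<\infty.
\end{equation}
This implies that $\vartheta_u$ is absolutely continuous, and hence that $|\pi_uE|>0$, for $\nu$-almost every $u$.

Each term in \eqref{ac} is finite. Let $l\in T_i$, and take $q$, $J$ and $\G$ as in Section \ref{dimzero}. Put $g_u:=1_{[-3,3]}\,{\rm sgn}(P_l\vartheta_u)$. The $l$-th term equals
$$
\iint P_lg_u(y-tu)\,d\nu(u)\,d\vartheta(y,t).
$$
We split $P_l$ into the at most $CL_{J+1}$ operators $Q$ from Subsection \ref{dyadic}, and consider
$$
F(y,t):=\int Qg_u(y-tu)\,d\nu(u).
$$
The spectrum of $F$ lies in the disc of radius $2^{l+3}$. As in Lemma \ref{bern},
$$
|F(z)|^q\le C^q\int_{\RR^2}|F(z')|^q\,2^{2l}(1+2^l|z-z'|)^{-10}\,dz'.
$$
For $z'=(y',t')$, the integral of $(1+2^l|z-z'|)^{-10}$ against $d\vartheta(z)$ is at most $C2^{-la}\chi(t')$. We also have $\|Qg_u\|_q\le C$. Proposition \ref{dec} with $w\equiv1$, together with \eqref{Gamma}, therefore gives
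$$
\int|F|\,d\vartheta\le C\Big(2^{l(2-a)}\prod_{j\in\G}\ga_j\Big)^{1/q}\le C\big(2^{l(1-a)}\,m_1\cdots m_J\,\Ga_l\big)^{1/q},
$$
where $C$ does not depend on $l$ or $q$. By \eqref{count}, $m_1\cdots m_J\le2^{l(a-1)}$ for large $l$. For such $l$, the $l$-th term in \eqref{ac} is thus at most $CL_{J+1}\Ga_l^{1/q}\le C\ve_l$. Now \eqref{ac} follows from \eqref{small}.

\medskip
\noindent{\bf Case 2: $d:=\dim_HE\le1$.} We may assume that $d>0$. Let $0<\ve<d$, and identify $\RR^2$ with $\mathbb C$. Choose a compact set $E'\subset E$ which carries a Frostman measure of exponent $d-\ve/2$, and a compact Ahlfors regular set $Z\subset\mathbb C$ of dimension $1-d+\ve$. The product of the two measures has finite $b$-energy for some $b\in(1,2)$. For $x,z\in\mathbb C$,
$$
\int_{|c|\le1}|x+cz|^{-b}\,dc\le C_b\,(|x|+|z|)^{-b},
$$
as one sees by distinguishing whether $|x|\ge2|z|$ or not. So, for almost every $c$ in the unit disc, the image of the product measure under $(x,z)\mapsto x+cz$ has finite $b$-energy. We fix such a $c$. Then $\dim_H(E'+cZ)>1$.

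By Case 1, the set $\pi_uE'+\pi_u(cZ)$ has positive measure for $\nu$-almost every $u$. It is a Lipschitz image of $\pi_uE'\times Z$, and $Z$ has Minkowski dimension $1-d+\ve$. Hence
$$
1\le\dim_H\pi_uE+1-d+\ve.
$$
Letting $\ve\to0$ along a sequence, we get $\dim_H\pi_uE\ge d$ for $\nu$-almost every $u$. The reverse inequality is trivial, and Theorem \ref{proj} is proved. \qed

\end{document}
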